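\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\para}{\mathrm{par}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Commensurated subgroups of cocompact lattices\\ in split non-archimedean groups}
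\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be an $S$-arithmetic group of higher rank. The Margulis--Zimmer conjecture asserts that every subgroup commensurated by $\Gamma$ is finite or $S'$-arithmetic for some $S'\subseteq S$. The cases in the literature depend on unipotent elements of $\Gamma$.

We prove the conjecture for all irreducible cocompact lattices in products of split simple groups over non-archimedean local fields, in every characteristic. This includes the cocompact lattices of $\SL_n(\Qb_p)$ for $n\ge3$ and the quaternionic lattices in products of trees. The method is to attach to each boundary point of the building a closed subgroup of a totally disconnected completion of $\Gamma$, in such a way that the Haar measures of these subgroups compute an averaged form of the scale.
\end{abstract}

\section{Introduction}

\subsection{Background and scope}

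Two subgroups of a group are \defbold{commensurate} if their intersection has finite index in both, and a subgroup is \defbold{commensurated} if it is commensurate with all its conjugates. In an $S$-arithmetic group of higher rank, every normal subgroup is finite or of finite index, by Margulis's normal subgroup theorem. Commensurated subgroups are more plentiful: for instance, $\SL_n(\Zb[1/p])$ commensurates $\SL_n(\Zb)$. In the late 1970s Margulis and Zimmer conjectured that there are no other kinds of example, that is, every commensurated subgroup is finite or $S'$-arithmetic for some $S'\subseteq S$. See \cite[\S1]{SW} for the formulation over global fields and the history.

Venkataramana \cite{Ven} proved the conjecture for arithmetic groups of $\Qb$-rank at least $2$. Shalom and Willis \cite{SW} proved it for Chevalley groups over number fields, apart from some cases involving $\SL_2$. Recently Shalom, Venkataramana and Willis \cite{SVW} settled all non-cocompact irreducible lattices in real semisimple groups of higher rank, and also certain Chevalley groups over function fields. All these arguments work with unipotent subgroups of the lattice, and so do not reach anisotropic groups.

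The approach of \cite{SW,SVW} starts from the fact that a commensurated subgroup of $\Gamma$ is the preimage of a compact open subgroup $U$ under a homomorphism from $\Gamma$ to a totally disconnected, locally compact (t.d.l.c.) group $G$. One then studies Willis's \defbold{scale} $s_G(g)$, which is the exponential growth rate of $|U:U\cap g^{-n}Ug^{n}|$.

Our starting point is an idea of Reid \cite[Theorem~1.1 and Corollary~1.2]{Reid}. Suppose that $G$ acts properly on a complete CAT(0) space and that $g\in G$ is hyperbolic, with attracting point $\xi$. Then the group
\[
\para_G(g\inv):=\{z\in G\mid \{g^{-n}zg^n\mid n\ge0\}\text{ is relatively compact}\}
\]
is the stabilizer $G_\xi$, and $s_G(g)=\Delta_{G_\xi}(g)$. Thus the growth of an index along a ray is given by the modular function of a subgroup that depends only on the endpoint of the ray. In the Margulis--Zimmer problem $G$ need not act on the building; only its dense subgroup $\Gamma$ does. We show that one can nevertheless attach subgroups of $G$ to boundary points so that Reid's formula holds on average, and we use this to prove the conjecture in the following setting.

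\begin{hyp}\label{hyp:main}
Let $F$ be a global field and let $\bG$ be a simply connected, absolutely almost simple, anisotropic $F$-group, such that $\bG(F_v)$ is compact for every archimedean place $v$. Let $S$ be a finite set of non-archimedean places such that $\bG$ splits over $F_v$ for all $v\in S$. Write $H_v=\bG(F_v)$ and $H=\prod_{v\in S}H_v$, and suppose that the ranks of the groups $H_v$ sum to at least $2$. Let $\Gamma\le\bG(F)$ be $S$-arithmetic, so that $\Gamma$ is a cocompact lattice in $H$.
\end{hyp}

\subsection{Commensurated subgroups}

Fix a hyperspecial maximal compact subgroup $K=\prod_{v\in S}K_v$ of $H$. For $T\subseteq S$, let $\Gamma_T$ consist of the elements of $\Gamma$ that lie in $K_v$ for all $v\in S\setminus T$. This is a $T$-arithmetic group commensurated by $\Gamma$, and $\Gamma_\emptyset$ is finite.

\begin{thm}[See Section~\ref{sec:end}]\label{thm:main}
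Assume Hypothesis~\ref{hyp:main}. Then every commensurated subgroup of $\Gamma$ is commensurate with $\Gamma_T$ for some $T\subseteq S$.
\end{thm}

By Margulis's arithmeticity theorem \cite[Chapter~IX]{Mar}, this accounts for every irreducible cocompact lattice in a finite product of split, simply connected simple groups over non-archimedean local fields, of total rank at least $2$. For a single factor the result reads as follows.

\begin{cor}[See Section~\ref{sec:end}]\label{cor:simple}
Let $H$ be a split, simply connected simple group of rank at least $2$ over a non-archimedean local field, and let $\Gamma$ be a cocompact lattice in $H$.
\begin{enumerate}[(i)]
\item Every commensurated subgroup of $\Gamma$ is finite or of finite index.
\item Every homomorphism from $\Gamma$ to a t.d.l.c.\ group either has relatively compact image, or has finite kernel and discrete image.
\end{enumerate}
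\end{cor}

\begin{rem}
We do not settle the conjecture when $\bG$ is isotropic but not split at some place of $S$. The proof needs the rank one Levi subgroups of $H$ to act in a tempered way (Proposition~\ref{prop:tempered}); an unspecified spectral gap would not be enough.
\end{rem}

\subsection{Subgroups attached to boundary points}

The conclusion of Theorem~\ref{thm:main} is unaffected by passing to a subgroup of finite index. Now $\Gamma$ is residually finite and has finitely many conjugacy classes of finite subgroups. So from here on we assume Hypothesis~\ref{hyp:main}, with $\Gamma$ torsion-free and contained in an $S$-arithmetic congruence subgroup $\Gamma^*$.

Let $\mu$ be the invariant probability measure on $X=\Gamma\backslash H$. We regard functions on $X$ as $\Gamma$-invariant functions on $H$. Since $\Gamma$ acts freely on $H/K$, we may fix $r:H\to\Gamma$ with $r(1)=1$ and $r(\gamma hk)=\gamma r(h)$ for all $\gamma\in\Gamma$, $h\in H$ and $k\in K$.

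\begin{defn}\label{defn:exponent}
Let $\varphi:\Gamma\to G$ be a homomorphism to a second countable t.d.l.c.\ group, and let $U\le G$ be compact and open. For $V\le G$ and $h\in H$ write $V_h=\varphi(r(h))V\varphi(r(h))\inv$. Set
\[
\ell(h,h')=\log|U_h:U_h\cap U_{h'}|,\qquad L(g)=\int_X\ell(h,hg)\,d\mu(h).
\]
The \defbold{exponent} of $g\in H$ is $\chi(g)=\lim_{n\to+\infty}L(g^n)/n$.
\end{defn}

One can think of $\chi$ as an averaged logarithm of the scale. Let $A$ be a maximal split torus of $H$ adapted to $K$. For unbounded $b\in A$, the group $Q=\para_H(b\inv)$ is the stabilizer of the attracting point of $b$ on the boundary of the building, so $H/Q$ is a set of boundary points.

\begin{thm}[See Section~\ref{sec:scale}]\label{thm:boundary}
Retain the notation of Definition~\ref{defn:exponent}. Let $b\in A$ and $Q=\para_H(b\inv)$. There is a Borel family $(C(h))_{h\in H}$ of closed amenable subgroups of $G$ with the following properties.
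\begin{enumerate}[(i)]
\item $C(\gamma hz)=\varphi(\gamma)C(h)\varphi(\gamma)\inv$ for all $\gamma\in\Gamma$, $h\in H$ and $z\in Q$.
\item If $m_h$ is a Haar measure on $C(h)$, then
\[
\chi(b)=\int_X\log\frac{m_h(C(h)\cap U_{hb})}{m_h(C(h)\cap U_h)}\,d\mu(h).
\]
\end{enumerate}
\end{thm}

Here \defbold{Borel} means that $\{h\mid C(h)\cap O\neq\emptyset\}$ is a Borel set for every compact open $O\subseteq G$. The groups $C(h)$ are analogues of the closed contraction groups of Baumgartner--Willis, and (ii) is a version for cocycles of \cite[Proposition~3.21]{BW}.

\subsection{Vanishing of the exponent}

Say that $\Lambda\le\Gamma$ is \defbold{unbounded at $v$} if its projection to $H_v$ is not relatively compact.

\begin{thm}[See Section~\ref{sec:vanish}]\label{thm:vanish}
Retain the notation of Definition~\ref{defn:exponent}, and suppose that $\Lambda=\varphi\inv(U)$ is unbounded at every $v\in S$. Then $\chi$ vanishes on $A$.
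\end{thm}

The proof takes $b$ on a wall of the Weyl chamber. The measures $m_h$ can then be normalized coherently, and the volume of $C(h)\cap U$ becomes a function on $H/Q$. Temperedness gives an upper bound on the tails of this function, while its transformation law under $\Lambda$ gives a lower bound. For a well-chosen wall, the upper bound is as strong as the lower bound supplied by a single element of $\Lambda$. Using two elements gives a contradiction.

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:vanish} and property (T) for the completion, except when $\Lambda$ lies in a lattice in a single tree. That case belongs to the Greenberg--Shalom problem and needs a separate argument. The closest earlier work on it is that of Fisher--Mj--van Limbeek \cite{FMvL}, who use harmonic maps to treat normal subgroups of lattices with dense commensurator.

Three other borrowed ideas should be mentioned. The plan of first showing that an exponent vanishes and then applying property (T) is that of Brown--Fisher--Hurtado \cite{BFH}. Untwisting a cocycle by means of a commuting subgroup with a spectral gap is familiar from Popa's work \cite{Popa}. The deduction of exponential tails from a spectral gap goes back to Gromov--Milman \cite{GM}.

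\section{Preliminaries}

\subsection{Completions}

Let $\Lambda$ be a commensurated subgroup of $\Gamma$. The \defbold{completion} $G=\Gamma/\!\!/\Lambda$ is the closure of the image of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$. It is a second countable t.d.l.c.\ group, the natural map $\varphi:\Gamma\to G$ has dense image, and $\Lambda=\varphi\inv(U)$ for a compact open subgroup $U$; see \cite[\S3]{SW}.

\begin{thm}[Schlichting \cite{Sch}, Bergman--Lenstra \cite{BL}]\label{thm:BL}
If the indices $|\Lambda:\Lambda\cap\gamma\Lambda\gamma\inv|$ are bounded over $\gamma\in\Gamma$, then $\Lambda$ is commensurate with a normal subgroup of $\Gamma$.
\end{thm}

Given a continuous action of $G$ by affine isometries on a Banach space, write $p_Uw=\int_U gw\,dg$ for the average with respect to normalized Haar measure on $U$.

\begin{lem}\label{lem:average}
Let $G$ be a t.d.l.c.\ group with a compact open subgroup $U$ and a dense subgroup $\Delta$. For each $\gamma\in\Delta$ there is a finite set $\Omega\subseteq\Delta$ such that, for every action as above and every point $w$,
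\[
\|\gamma p_Uw-p_Uw\|\le3\max_{\gamma'\in\Omega}\|\gamma'w-w\|.
\]
In particular, if $(w_n)$ is asymptotically fixed by each element of $\Delta$, then $(p_Uw_n)$ is asymptotically fixed by $G$, uniformly on compact sets.
\end{lem}

\begin{proof}
Let $U'=\gamma U\gamma\inv$ and $V=U\cap U'$. Let $\Omega$ consist of $\gamma$ together with representatives in $\Delta$ for the right cosets of $V$ in $U$ and in $U'$, and let $\epsilon$ be the maximum in the statement. Both $p_Uw$ and $p_{U'}w$ are averages of points $p_V\gamma'w$ with $\gamma'\in\Omega$, so both are within $\epsilon$ of $p_Vw$. Also $\gamma p_Uw=p_{U'}\gamma w$ is within $\epsilon$ of $p_{U'}w$. The last assertion follows because a compact subset of $G$ is covered by finitely many cosets $\gamma U$.
\end{proof}

\subsection{Split groups and their lattices}

Let $P=AN$ and $P^-$ be opposite Borel subgroups of $H$ containing $A$, and let $\Sigma$ be the set of simple roots, taken over all the factors. For a root $\alpha$ of $H_v$, let $q_\alpha$ be the order of the residue field of $F_v$. Let $Y$ be the cocharacter lattice. Evaluating cocharacters at the inverses of uniformizers gives a homomorphism $y\mapsto a_y$ from $Y$ to $A$, with $|\alpha(a_y)|=q_\alpha^{\pr{\alpha}{y}}$ and $A=a_Y(A\cap K)$. We call $y$ \defbold{regular} if $\pr{\alpha}{y}>0$ for all $\alpha\in\Sigma$.

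For $\alpha\in\Sigma$, let $H_\alpha\cong\SL_2(F_v)$ be generated by the root groups of $\pm\alpha$, and let $P_\alpha=\langle P,H_\alpha\rangle$. Define linear forms on $Y$ by
\[
\delta(y)=\sum_{\alpha'>0}\pr{\alpha'}{y}\log q_{\alpha'},\qquad \delta_\alpha(y)=\delta(y)-\pr{\alpha}{y}\log q_\alpha .
\]
Then $\delta(\alpha^\vee)=2\log q_\alpha$.

The \defbold{Iwasawa cocycle} $\beta:H\times H/P\to Y$ is defined by $gk\in Ka_{\beta(g,kP)}N$ for $k\in K$. It is locally constant. With respect to the $K$-invariant probability measure on $H/P_\alpha$, the Jacobian of $g$ at the image of $\xi\in H/P$ is $e^{-\delta_\alpha(\beta(g,\xi))}$.

We will often use the Howe--Moore theorem \cite{HM}: in a unitary representation of $H_v$ without nonzero invariant vectors, the matrix coefficients vanish at infinity.

\begin{lem}\label{lem:lattice}\
\begin{enumerate}[(i)]
\item The group $\Gamma$ is finitely generated, and its infinite normal subgroups have finite index. In particular $\Gamma$ has finite abelianization.
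\item The projection of $\Gamma$ to each proper subproduct of $H$ is dense, and the action of $H$ on $X$ is mixing.
\item Every $\Gamma$-orbit on $H/P$ is dense.
\item An infinite commensurated subgroup $\Lambda$ of $\Gamma$ is Zariski dense in $\bG$. In particular $\Lambda$ is not covered by finitely many proper subvarieties, each defined over one of the fields $F_v$.
\end{enumerate}
\end{lem}

\begin{proof}
Finite generation follows from cocompactness, and the rest of (i) is the normal subgroup theorem \cite[Chapter~VIII]{Mar}. Part (ii) follows from strong approximation \cite[II.6.8]{Mar} and the Howe--Moore theorem.

For (iii), let $x\in X$ and let $O\subseteq X$ be an orbit of a small congruence subgroup $J=(J\cap N)(J\cap P^-)$ of $K$. Take $a=a_y$ with $y$ regular. By mixing, $xJa^{-n}$ meets $O$ for some $n\ge0$. Since $a^n(J\cap P^-)a^{-n}\le J$, it follows that $xP$ meets $O$. Thus every $P$-orbit on $X$ is dense, which is equivalent to (iii).

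For (iv), the identity component of the Zariski closure of $\Lambda$ is nontrivial and normalized by $\Gamma$, so it is $\bG$ by Borel density. For the last assertion, embed the fields $F_v$ in a common extension of $F$, over which $\bG$ is still irreducible.
\end{proof}

\subsection{Unitary representations}

Write $\rho$ for the action of $H$ by right translation on functions, and $L^2_0$ for the square-integrable functions with integral zero. Let $X^*=\Gamma^*\backslash H$. A unitary representation is \defbold{tempered} if it is weakly contained in the regular representation.

\begin{prop}\label{prop:tempered}
Let $\alpha\in\Sigma$.
\begin{enumerate}[(i)]
\item The representation of $H_\alpha$ on $L^2_0(X^*)$ is tempered. Hence there is a constant $c_0$ such that if $w,w'\in L^2_0(X^*)$ are fixed by $K\cap H_\alpha$, and $s\in A\cap H_\alpha$ has $\tau=\log|\alpha(s)|\ge0$, then
\[
|\pr{\rho(s)w}{w'}|\le c_0(1+\tau)e^{-\tau/2}\|w\|\,\|w'\|.
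\]
\item There is a compactly supported probability measure $\theta$ on $H_\alpha$ such that $\rho(\theta)$ has norm less than $1$ on $L^2_0(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H_v$ be the factor containing $H_\alpha$. It has no nonzero invariant vectors in $L^2_0(X^*)$.

Suppose $H_v=\SL_n(F_v)$ with $n\ge3$. Then $H_\alpha$ normalizes a unipotent subgroup $F_v^2$, acting in the standard way, and $F_v^2$ has no nonzero invariant vectors by the Howe--Moore theorem. Since $H_\alpha$ is transitive on the nontrivial characters of $F_v^2$, with abelian stabilizer, Mackey's theorem shows that the representation of $H_\alpha$ is induced from an abelian subgroup. It is therefore tempered.

If $\bG$ is not of type $A$, then $F$ has characteristic zero, since anisotropic groups over global function fields are of type $A$ \cite{Har}. In this case we use Oh's theorem \cite[Theorem~1.1 and \S4]{Oh}: for a split simple group of rank at least $2$ over a non-archimedean local field of characteristic zero, every unitary representation without nonzero invariant vectors restricts to a tempered representation of each $H_\alpha$.

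If $\bG$ is of type $A_1$, it is the norm one group of a quaternion division algebra, totally definite if $F$ is a number field. By the Jacquet--Langlands correspondence, the constituents of $L^2_0(X^*)$ come from cuspidal automorphic representations of $\mathrm{GL}_2$, holomorphic of parallel weight $2$ in the number field case. These are tempered at all non-archimedean places, by the Ramanujan conjecture as proved in \cite{Bla} and in \cite{Dri}, \cite[Th\'eor\`eme~VI.10]{Laf}.

The estimate in (i) is the bound of Cowling--Haagerup--Howe \cite{CHH} by the Harish-Chandra function of $\SL_2(F_v)$. By (i), $H_\alpha$ does not have almost invariant vectors in $L^2_0(X^*)$. This property passes to the ergodic finite cover $X$ by \cite[Lemma~3.1]{KM}, which gives (ii).
\end{proof}

\begin{thm}[Shalom {\cite[Theorems~6.1 and~4.1]{Sha}}]\label{thm:shalom}\
\begin{enumerate}[(i)]
\item A compactly generated, second countable locally compact group without property (T) has a continuous affine isometric action on a Hilbert space without almost fixed points.
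\item Suppose $|S|\ge2$ and that $\Gamma$ has such an action. Then its linear part has a nonzero subrepresentation that extends to a continuous representation of $H$ factoring through some $H_v$.
\end{enumerate}
\end{thm}

\section{The subgroups attached to boundary points}

In this section and the next we use the notation of Definition~\ref{defn:exponent}. By Lemma~\ref{lem:lattice}(i), the modular function of $G$ is trivial on $\varphi(\Gamma)$, so the groups $U_h$ all have the same Haar measure. Thus $\ell$ is a $\Gamma$-invariant pseudometric on $H/K$. Replacing $U$ by another compact open subgroup changes $\ell$ by a bounded amount.

It follows that $L$ is symmetric, subadditive and $K$-bi-invariant. Hence the limit $\chi$ exists and does not depend on $U$. Writing $\chi(y)=\chi(a_y)$, we obtain a subadditive function on $Y$ that is invariant under the Weyl group and satisfies $\chi(ny)=|n|\chi(y)$.

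Since $\Gamma$ is cocompact, $r(h)\inv h$ stays in a compact set. This has the following consequence.
\begin{equation}\label{eq:finite}
\text{If $\Omega\subseteq H$ is compact, then }\{r(h)\inv r(hz)\mid h\in H,\ z\in\Omega\}\text{ is finite.}
\end{equation}
In particular $\ell(h,hz)$ is bounded for $h\in H$ and $z\in\Omega$.

\subsection{The scale formula}\label{sec:scale}

Fix $b\in A$ and let $Q=\para_H(b\inv)$. Given $h\in H$ and a compact open subgroup $V$ of $G$, we abbreviate
\[
V_i=V_{hb^i},\qquad V_{[i,j]}=\bigcap_{i\le n\le j}V_n,\qquad V_{[i,\infty)}=\bigcap_{n\ge i}V_n .
\]
Define
\[
C^V(h)=\ol{\bigcup_{i\ge0}V_{[i,\infty)}},\qquad C(h)=\bigcap_VC^V(h).
\]
It is enough to intersect over a descending sequence of groups $V$ forming a base at the identity. For $z\in Q$ set
\[
\sigma(h,z)=\log\frac{m_h(C(h)\cap U_{hz})}{m_h(C(h)\cap U_h)}.
\]
The ratio inside the logarithm is a quotient of two indices, each at most $e^{\ell(h,hz)}$, so
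\begin{equation}\label{eq:sigma}
|\sigma(h,z)|\le\ell(h,hz).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
The group $C^V(h)$ is the closure of an ascending union of compact groups. It is therefore amenable, and so is its closed subgroup $C(h)$. A compact open set $O$ meets $C^V(h)$ if and only if there is $i$ such that $O$ meets $V_{[i,j]}$ for all $j$. It meets $C(h)$ if and only if it meets every $C^V(h)$. So the families are Borel, and the same follows for the indices and sets used below.

Equivariance under $\Gamma$ is clear. If $z\in Q$, then $hzb^n=hb^n(b^{-n}zb^n)$, and the last factor stays in a compact set for $n\ge0$. By \eqref{eq:finite}, given $V$ there is $V'$ with $V'_{hzb^n}\le V_{hb^n}$ for all $n\ge0$. Hence $C(hz)\le C(h)$, and equality holds by symmetry. This proves (i).

Define $\sigma^V(h,b^n)$ in the same way as $\sigma(h,b^n)$, using $C^V(h)$ in place of $C(h)$. There are finitely many cosets of $U_h\cap U_{hb}$ in $U_h$ and in $U_{hb}$. By compactness, once $V$ is small enough, those that meet $C^V(h)$ are exactly those that meet $C(h)$. So $\sigma^V(h,b)\to\sigma(h,b)$ pointwise and boundedly, and it suffices to prove that $\int\sigma^V(h,b)\,d\mu=\chi(b)$ for each $V$.

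Since $C^V(hb)=C^V(h)$, we have $\int\sigma^V(h,b^n)\,d\mu=n\int\sigma^V(h,b)\,d\mu$. Changing $U$ alters $\sigma^V(h,b^n)$ by an amount bounded independently of $h$ and $n$, so we may take $U=V$. Writing $W_i=C^V(h)\cap V_i$, we then have
\begin{equation}\label{eq:two}
\sigma^V(h,b^n)=\log|W_n:W_n\cap W_0|-\log|W_0:W_0\cap W_n|.
\end{equation}
This is at most $\ell(h,hb^n)$, which gives $\int\sigma^V(h,b)\,d\mu\le\chi(b)$.

For the reverse inequality, let $R$ be a bound for $|V_0:V_0\cap V_1|=|V_1:V_0\cap V_1|$ over all $h$. Given $k\ge1$, call $h$ \defbold{good} if
\[
W_0\subseteq W_1V_{[k,\infty)}\qquad\text{and}\qquad V_{[0,k]}\subseteq V_{-1}V_{[0,\infty)}.
\]
For each $h$, both conditions hold for all large $k$. Indeed, each of the finitely many right cosets of $W_0\cap W_1$ in $W_0$ is open in $C^V(h)$, and so meets some $V_{[k,\infty)}$. Also, the compact groups $V_{[0,k]}$ decrease to a subset of the open set $V_{-1}V_{[0,\infty)}$. (The second argument is that of \cite[Lemma~1]{Wil}.) Thus the measure $\epsilon_k$ of the set of points of $X$ that are not good tends to $0$.

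Fix $k$ and $n\ge k$. Call $i\in[0,n]$ good if $hb^i$ is good, and let $e=e(h)$ be the number of $i\in[0,n]$ that are not good. We estimate the two terms of \eqref{eq:two}.

Let $D=V_{[n,\infty)}$, which is a subgroup of $W_n$. If $i\le n-k$ is good, then $W_iD\subseteq W_{i+1}D$, because $V_{[i+k,\infty)}\le D$. For any $i$, the set $W_iD$ is covered by $R$ left translates of $W_{i+1}D$. By induction $W_0$ is covered by $R^{e+k}$ left translates of $W_nD=W_n$. Hence
\begin{equation}\label{eq:den}
|W_0:W_0\cap W_n|\le R^{e+k}.
\end{equation}

Next let $E=V_{[n,n+k]}$ and $J=V_{[0,n+k]}$. For $1\le i\le n$, the indices $|V_{[i,n+k]}:V_{[i-1,n+k]}|$ and $|V_{[i,\infty)}:V_{[i-1,\infty)}|$ count the right cosets of $V_{i-1}$ that meet $V_{[i,n+k]}$ and $V_{[i,\infty)}$ respectively. Both are at most $R$, and they are equal if $i$ is good. Multiplying over $i$ gives $|E:J|\le R^e|D:D\cap J|$. Since $J\le E\cap V_0$ and $|D\cap V_0:D\cap J|\le|E\cap V_0:J|$, it follows that
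\[
|E:E\cap V_0|\le R^e|D:D\cap V_0|\le R^e|W_n:W_n\cap W_0|.
\]
As $|V_n:E|\le R^k$, we obtain
\begin{equation}\label{eq:num}
|V_n:V_n\cap V_0|\le R^{e+k}|W_n:W_n\cap W_0|.
\end{equation}

By \eqref{eq:two}, \eqref{eq:den} and \eqref{eq:num}, we have $\sigma^V(h,b^n)\ge\ell(h,hb^n)-2(e+k)\log R$. Now $\int e\,d\mu=(n+1)\epsilon_k$. Integrating, dividing by $n$ and letting $n\to+\infty$ gives
\[
\int\sigma^V(h,b)\,d\mu\ge\chi(b)-2\epsilon_k\log R .
\]
Letting $k\to+\infty$ completes the proof.
\end{proof}

\subsection{Normalizing the Haar measures}

By Theorem~\ref{thm:boundary}(i), the function $\sigma$ is a cocycle on $X\times Q$:
\[
\sigma(h,zz')=\sigma(h,z)+\sigma(hz,z').
\]
When $b$ lies on a wall, this cocycle is cohomologous to a homomorphism.

\begin{prop}\label{prop:normal}
Let $\alpha\in\Sigma$ and let $b=a_y$, where $\pr{\alpha}{y}=0$ and $\pr{\alpha'}{y}>0$ for all other $\alpha'\in\Sigma$, so that $Q=P_\alpha$. Then there are a homomorphism $f:Q\to\Rb$ and a $(K\cap Q)$-invariant Borel function $u:X\to\Rb$ with the following properties.
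\begin{enumerate}[(i)]
\item We have $f(b)=\chi(b)$, and $f$ vanishes on $H_\alpha$, on $N$ and on $K\cap Q$.
\item For almost every $h$ and all $z\in Q$, we have $|u(hz)-u(h)+f(z)|\le\ell(h,hz)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f(z)=\int\sigma(h,z)\,d\mu(h)$. This is a homomorphism vanishing on the open subgroup $K\cap Q$, and $f(b)=\chi(b)$ by Theorem~\ref{thm:boundary}. It vanishes on $H_\alpha$ and $N$, because these groups are generated by compact subgroups.

The formula $z\cdot w=\rho(z)w+\sigma(\cdot,z)-f(z)$ defines a continuous affine isometric action of $Q$ on the real Hilbert space $L^2_0(X)$. With $\theta$ as in Proposition~\ref{prop:tempered}(ii), the map $w\mapsto\int z\cdot w\,d\theta(z)$ is a strict contraction, so it has a unique fixed point $w_0$. Since $b$ commutes with $H_\alpha$, it fixes $w_0$.

As $H$ has rank at least $2$, we have $y\ne0$. So $b$ is ergodic on $X$, and $w_0$ is its only fixed point. Hence $w_0$ is fixed by the Levi subgroup of $Q$, which centralizes $b$. For $z$ in the unipotent radical of $Q$ we have
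\[
\|z\cdot w_0-w_0\|=\|b^{-n}zb^n\cdot w_0-w_0\|\to0 .
\]
Thus $Q$ fixes $w_0$.

In particular $w_0$ is $\rho(K\cap Q)$-invariant, so we may choose a $(K\cap Q)$-invariant representative $u$ of $-w_0$. For each $z\in Q$ we have $\sigma(h,z)=u(hz)-u(h)+f(z)$ almost everywhere. Both sides depend only on the image of $z$ in the countable set $Q/(K\cap Q)$, so a single null set serves for all $z$. Now (ii) follows from \eqref{eq:sigma}.
\end{proof}

\section{Vanishing of the exponent}\label{sec:vanish}

\subsection{An upper bound on the tails}

\begin{lem}\label{lem:tail}
Retain the notation of Proposition~\ref{prop:normal}. Let $s\in A\cap H_\alpha$ be such that $g=bs$ has the form $a_{y'}$ with $y'$ regular, and let $\tau=\log|\alpha(s)|>0$. If $t>0$ and $t(\chi(g)-\chi(b))<\tau$, then $e^{tu}$ is integrable on $X$.
\end{lem}

\begin{proof}
We have $\chi(b)=f(g)\le\chi(g)$, by \eqref{eq:sigma}. Choose $\epsilon>0$ so that $\kappa=\chi(g)-\chi(b)+\epsilon$ satisfies $t\kappa<\tau$. Let $d=|\Gamma^*:\Gamma|$ and define subsets of $X$ by
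\[
E_n=\{h\mid u(h)>u_0+n\kappa\},\qquad D_n=\{h\mid \ell(h,hg^{-n})\le n(\chi(g)+\epsilon)\},
\]
where the constant $u_0$ is large enough that $d^2\mu(E_0)\le1/4$. By Proposition~\ref{prop:normal}(ii), almost every $h\in E_n\cap D_n$ satisfies $hg^{-n}\in E_0$.

We claim that $\mu(E_n\cap D_n)\ge\mu(E_n)/2$ for large $n$. Let $I=(I\cap N)(I\cap P^-)$ be the standard Iwahori subgroup of $K$, so that the averaging operators satisfy $p_I=p_{I\cap N}\,p_{I\cap P^-}$. The set $E_n$ is invariant under $I\cap N$. The set $D_n$ is invariant under $I\cap P^-$, because $g^n(I\cap P^-)g^{-n}\le K$. Hence
\[
\mu(E_n\cap D_n)=\pr{p_{I\cap N}1_{E_n}}{p_{I\cap P^-}1_{D_n}}=\pr{1_{E_n}}{p_I1_{D_n}}.
\]
Since $g$ is ergodic, Kingman's subadditive ergodic theorem gives $\mu(D_n)\to1$. There are only finitely many $I$-orbits on $X$, so $p_I1_{D_n}\ge1/2$ everywhere for large $n$. This proves the claim.

Let $E_n^*$ be the image of $E_n$ in $X^*$. It has measure at most $d\mu(E_n)$. The functions $1_{E_n^*}$ and $\rho(b^{-n})1_{E_0^*}$ are both fixed by $K\cap H_\alpha$. So for large $n$, Proposition~\ref{prop:tempered}(i) gives
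\begin{align*}
\tfrac12\mu(E_n)&\le\pr{\rho(g^{-n})1_{E_0^*}}{1_{E_n^*}}=\pr{\rho(b^{-n})1_{E_0^*}}{\rho(s^n)1_{E_n^*}}\\
&\le d^2\mu(E_0)\mu(E_n)+c_0(1+n\tau)e^{-n\tau/2}\sqrt{d\mu(E_n)}.
\end{align*}
Therefore $\mu(E_n)=O(n^2e^{-n\tau})$. Since $t\kappa<\tau$, the lemma follows.
\end{proof}

\subsection{Contracting elements}

Over a non-archimedean field, an unbounded Zariski dense subgroup need not contain an element with an attracting point on $H/P$. Commensuration rules this out.

\begin{lem}\label{lem:regular}
Let $\Lambda$ be a commensurated subgroup of $\Gamma$ that is unbounded at every $v\in S$. Then some element of $\Lambda$ is conjugate in $H$ to an element of $a_y(A\cap K)$ with $y$ regular.
\end{lem}

\begin{proof}
For $\alpha\in\Sigma$, let $V_\alpha$ be the irreducible representation of the relevant factor $H_v$ whose highest weight is the fundamental weight $\omega_\alpha$. Let $\mc L_\alpha$ be the closure of the image of $\Lambda$ in the projective space of $\End(V_\alpha)$. It is compact and closed under nonzero products. We first show that it contains an element of rank $1$.

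Let $p\in\mc L_\alpha$ have minimal rank $m$. Write a sequence in $\Lambda$ converging to $p$ in the Cartan decomposition of $H_v$, as $k_na_{y_n}k_n'$ with $y_n$ dominant. Passing to a subsequence, we may assume that $k_n\to k$ and $k_n'\to k'$, and that $\pr{\alpha'}{y_n}$ is constant for $\alpha'$ in some set $\Theta$ of simple roots of $H_v$ and tends to infinity for the others. Then $p=kp_0k'$, where $p_0$ acts by a scalar on each weight space. This scalar is nonzero exactly on the set $\Omega$ of weights $\omega$ such that $\omega_\alpha-\omega$ lies in the span of $\Theta$.

Note that the image $W$ of $p_0$ is $P$-invariant. Also $\Omega$ contains the lowest weight only if $\Theta$ contains every simple root of $H_v$. The same analysis applied to an unbounded sequence in $\Lambda$ shows that $m<\dim V_\alpha$.

Given $\gamma\in\Gamma$, the group $\Lambda'=\Lambda\cap\gamma\inv\Lambda\gamma$ has finite index in $\Lambda$. So $p=p'\lambda$ for some $\lambda\in\Lambda$ and some $p'$ in the closure of $\Lambda'$, and $\gamma p'\gamma\inv\in\mc L_\alpha$ has image $\gamma kW$. By Lemma~\ref{lem:lattice}(iii), compactness and the minimality of $m$, it follows that for every $h\in H_v$ some $q\in\mc L_\alpha$ has image $hW$. The product $pq$ is either zero or of rank $m$. Taking $h=(k')\inv w$, where $w$ represents an element of the Weyl group, we deduce that $w\Omega$ is either disjoint from $\Omega$ or equal to it.

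Suppose $m\ge2$. Every weight other than $\omega_\alpha$ is at most $\omega_\alpha-\alpha$, so $\alpha\in\Theta$ and $\omega_\alpha-\alpha\in\Omega$. Each simple reflection sends $\omega_\alpha$ to itself or to $\omega_\alpha-\alpha$, and therefore preserves $\Omega$. But then $\Omega$ contains the lowest weight, which forces $m=\dim V_\alpha$, a contradiction. Thus $m=1$.

The rest is a standard argument (compare \cite[\S3]{Ben}). Let $\mc L$ be the closure of $\Lambda$ in the product of the projective spaces. For each $\alpha$, some element of $\mc L$ has $\alpha$-component of rank $1$. By irreducibility and Lemma~\ref{lem:lattice}(iv), we can multiply these elements together, inserting elements of $\Lambda$ between them, so that no component of the product is zero. All the components then have rank $1$. After multiplying by one more element of $\Lambda$, they also have nonzero trace. Any $\lambda\in\Lambda$ sufficiently close to this product has a simple dominant eigenvalue on every $V_\alpha$, and such an element is conjugate to one of the stated form.
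\end{proof}

\begin{lem}\label{lem:pair}
Let $\Lambda$ be as in Lemma~\ref{lem:regular}. There are $\lambda_1,\lambda_2\in\Lambda$, regular elements $x_1,x_2\in Y$ and a nonempty compact open set $B\subseteq H/P$ such that the following hold.
\begin{enumerate}[(i)]
\item For $j=1,2$, we have $\lambda_jB\subseteq B$, and $\beta(\lambda_j,\xi)=x_j$ for all $\xi\in B$.
\item For each $\alpha\in\Sigma$, the images of $\lambda_1B$ and $\lambda_2B$ in $H/P_\alpha$ are disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\lambda\in\Lambda$ and $y$ as in Lemma~\ref{lem:regular}. Then $\lambda$ has a fixed point $\xi_+\in H/P$ that attracts an open Bruhat cell, uniformly on compact subsets, and $\beta(\lambda,\xi_+)=y$. Choose a compact open neighbourhood $B$ of $\xi_+$ in this cell such that $\lambda B\subseteq B$ and $\beta(\lambda,\cdot)=y$ on $B$.

Each $P_\alpha$ is a proper subgroup of $H$. So by Lemma~\ref{lem:lattice}(iv) there is $\lambda'\in\Lambda$ such that $\lambda'\xi_+$ lies in the cell and differs from $\xi_+$ in every $H/P_\alpha$. Multiplying $\lambda'$ on the left by a power of $\lambda$, we may assume $\lambda'\xi_+\in B$. The sets $\lambda^nB$ shrink to $\xi_+$. So for large $n$, the elements $\lambda_1=\lambda^n$ and $\lambda_2=\lambda'\lambda^n$ have the required properties, with $x_1=ny$ and $x_2=ny+\beta(\lambda',\xi_+)$.
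\end{proof}

\subsection{The choice of wall}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
The group $\Lambda=\varphi\inv(U)$ is commensurated, so Lemma~\ref{lem:pair} applies. Let $x=x_1+x_2$, and for $\alpha\in\Sigma$ let
\[
x^\alpha=2x-\pr{\alpha}{x}\alpha^\vee .
\]
Then $x^\alpha$ is orthogonal to $\alpha$ and positive on the other simple roots, and $\delta(x^\alpha)=2\delta_\alpha(x)>0$. Write $x=\sum n_\alpha\alpha^\vee$. The coefficients are positive, and $\pr{\alpha}{x}\le2n_\alpha$. We have
\[
\sum_{\alpha\in\Sigma}\frac{n_\alpha}{\pr{\alpha}{x}}\,x^\alpha=\Big(\sum_{\alpha\in\Sigma}\frac{2n_\alpha}{\pr{\alpha}{x}}-1\Big)x,
\]
and the coefficient on the right is at least $|\Sigma|-1\ge1$. So $x$ is a positive rational combination of the $x^\alpha$. Setting $c=\max_{\alpha}\chi(x^\alpha)/\delta(x^\alpha)$, we deduce by subadditivity that
\begin{equation}\label{eq:convex}
\chi(x)\le c\,\delta(x).
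\end{equation}

Suppose for a contradiction that $c>0$, and fix $\alpha$ attaining the maximum. Apply Proposition~\ref{prop:normal} to $b=a_{x^\alpha}$, obtaining $f$ and $u$. Let $g=a_{2x}$ and $s=b\inv g\in A\cap H_\alpha$. Then
\[
\tau:=\log|\alpha(s)|=2\pr{\alpha}{x}\log q_\alpha=\delta(2x)-\delta(x^\alpha).
\]
By \eqref{eq:convex} and the choice of $\alpha$, we have $\chi(g)-\chi(b)\le c\tau$. So Lemma~\ref{lem:tail} shows that $e^{tu}$ is integrable for $0<t<1/c$. Also $f(g)=f(b)=c\,\delta(x^\alpha)$, that is,
\begin{equation}\label{eq:f}
f(a_x)=c\,\delta_\alpha(x).
\end{equation}

Define $\phi:H/Q\to\Rb$ by $\phi(kQ)=u(k)$ for $k\in K$, and let $\nu$ be the $K$-invariant probability measure on $H/Q$. Since $K$ is compact and open in $H$, the function $e^{t\phi}$ is $\nu$-integrable for $0<t<1/c$.

Let $B'$ be the image of $B$ in $H/Q$. Every point of $B'$ has the form $kQ$ with $k\in K$ and $kP\in B$, and then $\lambda_jk=k'z$ with $k'\in K$ and $z\in a_{x_j}N$. Since $\varphi(\lambda_j)\in U$, we have $U_{\lambda_jk}=U=U_{k'}$, so $\ell(\lambda_jk,k')=0$. Apply Proposition~\ref{prop:normal}(ii) to the point $\lambda_jk$, which represents the same point of $X$ as $k$, and to the element $z\inv$. This gives $u(k')=u(k)+f(z)$ for almost every $k$. In other words,
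\[
\phi(\lambda_j\xi)=\phi(\xi)+f(a_{x_j})\qquad\text{for almost every }\xi\in B'.
\]

The sets $\lambda_1B'$ and $\lambda_2B'$ are disjoint subsets of $B'$, and $\lambda_j$ has Jacobian $e^{-\delta_\alpha(x_j)}$ on $B'$. Hence
\[
\int_{B'}e^{t\phi}\,d\nu\ \ge\ \sum_{j=1}^2\int_{\lambda_jB'}e^{t\phi}\,d\nu\ =\ \sum_{j=1}^2e^{tf(a_{x_j})-\delta_\alpha(x_j)}\int_{B'}e^{t\phi}\,d\nu .
\]
For $0<t<1/c$ the integral on the left is finite and positive, so we can cancel it. The inequality of arithmetic and geometric means, together with \eqref{eq:f}, now gives
\[
(1-tc)\,\delta_\alpha(x)\ge\log4 .
\]
This is false for $t$ close to $1/c$.

Thus $c=0$, and $\chi(x)=0$ by \eqref{eq:convex}. The Weyl orbit of $x$ spans $Y\otimes\Qb$ and sums to zero, so every element of $Y$ has a positive multiple that is a sum of Weyl conjugates of $x$. Hence $\chi$ vanishes on $Y$, and therefore on $A$.
\end{proof}

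\section{Subgroups that are unbounded at every place}

In this section $\Lambda$ is a commensurated subgroup of $\Gamma$ that is unbounded at every $v\in S$, and $G=\Gamma/\!\!/\Lambda$, with $\Lambda=\varphi\inv(U)$. By Lemma~\ref{lem:lattice}(i), $G$ is compactly generated and unimodular.

\begin{lem}\label{lem:T}
The group $G$ has property (T).
\end{lem}

\begin{proof}
If $|S|=1$, then $\Gamma$ has property (T) by Kazhdan's theorem, and so does $G$. Suppose instead that $|S|\ge2$ and that $G$ does not have property (T). Take an action of $G$ as in Theorem~\ref{thm:shalom}(i). Since $\Gamma$ has finite abelianization, the component of the action along the invariant vectors of the linear part is trivial. So we may assume that the linear part has no nonzero invariant vectors.

By Lemma~\ref{lem:average}, $\Gamma$ has no almost fixed points. So by Theorem~\ref{thm:shalom}(ii), the linear part has a nonzero closed $\Gamma$-invariant subspace on which the action extends to some $H_v$. This subspace is $G$-invariant by density, so it contains a nonzero vector fixed by a compact open subgroup of $G$. That vector is fixed by a subgroup of finite index in $\Lambda$, which is unbounded at $v$. By the Howe--Moore theorem the vector is fixed by $H_v$, hence by $\Gamma$ and by $G$, a contradiction.
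\end{proof}

\begin{prop}\label{prop:full}
The group $\Lambda$ has finite index in $\Gamma$.
\end{prop}

\begin{proof}
Let $\pi$ be the representation of $G$ on $L^2(G)$ by conjugation, with Haar measure normalized so that $U$ has measure $1$. Let $\Pi$ be the representation of $H$ induced from $\pi\circ\varphi$. The map $\Phi(h)=1_{U_h}$ is a unit vector of $\Pi$, and by Jensen's inequality
\[
\pr{\Pi(g)\Phi}{\Phi}=\int_Xe^{-\ell(h,hg)}\,d\mu(h)\ge e^{-L(g)}.
\]
By Theorem~\ref{thm:vanish}, subadditivity and the Cartan decomposition, $L(g)=o(|g|)$, where $|g|$ is a word length on $H$. Let $\theta$ be the normalized Haar measure on a symmetric compact open generating set of $H$ containing $K$. Then $\pr{\Pi(\theta)^{2n}\Phi}{\Phi}\ge e^{-o(n)}$. So $\Pi(\theta)$ has norm $1$, and $\Pi$ has almost invariant vectors. Since $\Gamma$ is cocompact, it follows that $\pi\circ\varphi$ has a sequence of almost invariant unit vectors $w_n$ \cite[III.1.11]{Mar}.

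The probability densities $|w_n|^2\in L^1(G)$ are asymptotically fixed by $\Gamma$. By Lemma~\ref{lem:average}, the probability densities $p_U|w_n|^2$ are asymptotically fixed by $G$, uniformly on compact sets. Their square roots are almost invariant vectors for $\pi$. By Lemma~\ref{lem:T}, there is therefore a unit vector $w\in L^2(G)$ that is invariant under conjugation.

Let $O$ be the set of elements of $G$ that move $w$ by less than $1$ in the left regular representation. Then $O$ is a conjugation-invariant neighbourhood of the identity. It is relatively compact, because matrix coefficients of the regular representation vanish at infinity. If $V\subseteq O$ is a compact open subgroup, then all conjugates of $V$ lie in $O$, so the indices $|gVg\inv:V\cap gVg\inv|$ are bounded. By Theorem~\ref{thm:BL}, the infinite group $\Lambda$ is commensurate with a normal subgroup of $\Gamma$. The conclusion follows from Lemma~\ref{lem:lattice}(i).
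\end{proof}

\section{Subgroups of tree lattices}

Until Section~\ref{sec:end}, suppose that $H=H_1\times H_2$ with $H_i=\SL_2(F_i)$. Let $\Delta=\Gamma\cap(H_1\times K_2)$, which is a cocompact lattice in $H_1$. Let $\Lambda\le\Delta$ be an infinite subgroup commensurated by $\Gamma$.

Let $G$ be the closure of the diagonal image of $\Gamma$ in $(\Gamma/\!\!/\Lambda)\times H_2$. The projection of $\Gamma$ to $H_2$ is injective, so we regard $\Gamma$ as a dense subgroup of $G$. The closure $U$ of $\Lambda$ is then compact and open, with $U\cap\Gamma=\Lambda$. Let $\psi:G\to H_2$ be the projection, let $M=\ker\psi$, and let $G_1=\psi\inv(K_2)$. The group $G_1$ is open in $G$ and is the closure of $\Delta$, so it is compactly generated. We will show that $G_1$ is amenable and has property (T).

\subsection{Amenability}

\begin{lem}\label{lem:open}
The homomorphism $\psi$ is open and surjective.
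\end{lem}

\begin{proof}
Let $W$ be the image of $\psi(U)$ in $\mathrm{PGL}_2(F_2)$. It is compact and Zariski dense. Pink's theorem \cite[Theorem~0.2]{Pink}, in type $A_1$, provides a closed subfield $E\subseteq F_2$ and an $E$-form $\mathbf H$ of $\mathrm{PGL}_2$ such that $W\le\mathbf H(E)$ and $\ol{[W,W]}$ is the image of an open subgroup of the $E$-points of the simply connected cover of $\mathbf H$.

Each $\gamma\in\Gamma$ conjugates a Zariski dense subgroup of $W$ into $W$. So conjugation by $\gamma$ is defined over $E$, and the image of $\gamma$ lies in $\mathbf H(E)$. Since $\Gamma$ is dense in $H_2$, the closed group $\mathbf H(E)$ contains the image of $\SL_2(F_2)$, which forces $E=F_2$. Hence $\psi(U)$ is open. It follows that $\psi$ is open, and its image, being open and dense, is all of $H_2$.
\end{proof}

\begin{prop}\label{prop:amenable}
The group $G_1$ is amenable.
\end{prop}

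\begin{proof}
It suffices to show that $M$ is amenable. Let $\ol G$ and $\ol M$ be the quotients of $G$ and $M$ by the amenable radical of $M$, and let $\varphi:\Gamma\to\ol G$ be the natural map. Apply Theorem~\ref{thm:boundary} to $\varphi$, with $b\in A\cap H_2$ unbounded. Then $H_1\le Q$, so $C(h)$ depends only on the component of $h$ in $H_2$, and we regard $C$ as a function on $H_2$.

Indices do not increase under $\psi$. So by Lemma~\ref{lem:open}, $\ell(h,hb^n)$ is at least $\log|K_2:K_2\cap b^nK_2b^{-n}|$ minus a constant, and hence $\chi(b)>0$. If we had $|C(h)|\le2$ almost everywhere, then $n\chi(b)=\int\sigma(h,b^n)\,d\mu$ would be bounded. Thus $|C(h)|>2$ on a set of positive measure.

We claim that $\ol M$ normalizes $C(h)$ for almost every $h$. For a compact open set $O\subseteq\ol G$, let $\mc S(O)=\{h\in H_2\mid C(h)\cap O\neq\emptyset\}$. Given $g\in\ol M$, choose $\gamma_n\in\Gamma$ with $\varphi(\gamma_n)\to g$. For large $n$ we have $\varphi(\gamma_n)O\varphi(\gamma_n)\inv=gOg\inv$, and so $\mc S(gOg\inv)=\gamma_n\mc S(O)$. But $\gamma_n\to1$ in $H_2$, so $\gamma_n\mc S(O)\to\mc S(O)$ locally in measure. Hence $\mc S(gOg\inv)$ and $\mc S(O)$ differ by a null set. There are only countably many sets $O$, and normalizers of closed subgroups are closed. So the claim follows on letting $g$ range over a countable dense subset of $\ol M$.

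Choose $h$ such that $|C(h)|>2$ and $\ol M$ normalizes $C(h)$. Then $C(h)\cap\ol M$ is a closed amenable normal subgroup of $\ol M$, so it is trivial. Hence $C(h)$ lies in the centralizer $Z$ of $\ol M$ in $\ol G$. Since $\ol M$ has trivial centre, $Z$ embeds in $H_2=\SL_2(F_2)$ as a normal subgroup with more than two elements. So $Z$ maps onto $H_2$. By the open mapping theorem, $\ol G=Z\times\ol M$ as a topological group.

Let $W$ be the projection to $\ol M$ of the image of $U$ in $\ol G$, and let $\Lambda'=\varphi\inv(Z\times W)$. This is a commensurated subgroup of $\Gamma$. It contains $\Lambda$, so it is unbounded in $H_1$. Its image is dense in $Z\times W$, so it is also unbounded in $H_2$. By Proposition~\ref{prop:full}, $\Lambda'$ has finite index in $\Gamma$. Therefore $\ol M$ is compact, and $M$ is amenable.
\end{proof}

\subsection{Property (T)}

The group $\Delta$ acts freely and cocompactly on the Bruhat--Tits tree $\mc T$ of $H_1$. Each edge $e$ has an endpoint $e_0$ of type $0$ and an endpoint $e_1$ of type $1$, and $H_1$ is transitive on edges.

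Suppose that $\Delta$ acts by affine isometries on a real Hilbert space $\mc E$. A \defbold{form} is a map $\eta$ from the edges of $\mc T$ to $\mc E$ that is equivariant for the linear part of the action. The inner product of two forms is the average of $\pr{\eta(e)}{\eta'(e)}$ over the edges of $\Delta\backslash\mc T$. An equivariant map $\Phi$ from the vertices of $\mc T$ to $\mc E$ gives a form $d\Phi(e)=\Phi(e_1)-\Phi(e_0)$. A form is \defbold{harmonic} if its values on the edges at each vertex sum to zero. Summation by parts shows that the harmonic forms are exactly those orthogonal to all the differences $d\Phi-d\Phi'$.

\begin{prop}\label{prop:kazhdan}
The group $G_1$ has property (T).
\end{prop}

\begin{proof}
Suppose not, and let $G_1$ act on $\mc E$ as in Theorem~\ref{thm:shalom}(i). By Lemma~\ref{lem:average}, $\Delta$ has no almost fixed points, so the norms $\|d\Phi\|$ are bounded away from $0$. Fix an equivariant map $\Phi$, and let $\eta$ be the orthogonal projection of $d\Phi$ to the harmonic forms. Then $\pr{d\Phi}{\eta}>0$.

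Choose $\gamma_n\in\Gamma$ tending to infinity in $H_2$. For a locally constant function $\zeta$ on $\Delta\backslash H_1$, let $T_n\zeta(h)$ be the average of $\zeta(\gamma h)$ over $\gamma\in\Delta\backslash\Delta\gamma_n\Delta$. By Lemma~\ref{lem:lattice}(ii) we may identify $\Delta\backslash H_1$ with $X/K_2$, and then $T_n$ is the average of $\rho$ over $K_2\gamma_n\inv K_2\subseteq H_2$. So $T_n$ preserves integrals, and $T_n\zeta\to\int\zeta$ in $L^2$ by the Howe--Moore theorem. The convergence is also pointwise, since the functions $T_n\zeta$ are all fixed by one open subgroup of $H_1$ and hence lie in a finite-dimensional space.

Let $\mc E_n$ be the affine space of maps $w:G_1\gamma_nG_1\to\mc E$ that are equivariant for left multiplication by $G_1$. Make it an affine Hilbert space by averaging squared distances over the finite set $G_1\backslash G_1\gamma_nG_1=\Delta\backslash\Delta\gamma_n\Delta$. Then $G_1$ acts continuously and isometrically on $\mc E_n$ by right translation. For a vertex $y$, an edge $e$ and $\gamma\in\Delta\gamma_n\Delta$, put
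\[
\Phi_n(y)(\gamma)=\Phi(\gamma y),\qquad\eta_n(e)(\gamma)=\eta(\gamma e).
\]
This defines an equivariant map $\Phi_n$ and a harmonic form $\eta_n$ for $\mc E_n$. The properties of $T_n$ give $\|d\Phi_n\|=\|d\Phi\|$ and $\pr{d\Phi_n}{\eta_n}=\pr{d\Phi}{\eta}$. They also give, for all edges $e$ and $e'$,
\begin{equation}\label{eq:gram}
\lim_{n\to+\infty}\pr{\eta_n(e)}{\eta_n(e')}=\int_{\Delta\backslash H_1}\pr{\eta(he)}{\eta(he')}\,dh .
\end{equation}

Fix a vertex $o$, let $w_n=p_U\Phi_n(o)$, and consider the cocycles $c_n(\gamma)=\gamma w_n-w_n$ on $\Delta$. They vanish on $\Lambda$. Since $\|d\Phi_n\|$ is constant, Lemma~\ref{lem:average} shows that $\|c_n(\gamma)\|$ is bounded in $n$ for each $\gamma\in\Delta$. Fix a $\Delta$-equivariant map $y\mapsto\gamma_y$ from the vertices of $\mc T$ to $\Delta$. Then $y\mapsto\gamma_yw_n$ is an equivariant map to $\mc E_n$. As $\eta_n$ is harmonic, it follows that
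\begin{equation}\label{eq:pairing}
\pr{d\Phi}{\eta}=\text{the average over the edges $e$ of $\Delta\backslash\mc T$ of }\pr{c_n(\gamma_{e_1})-c_n(\gamma_{e_0})}{\eta_n(e)}.
\end{equation}

Now pass to an ultraproduct of the linear parts of the spaces $\mc E_n$. We obtain a cocycle $c_\infty$ vanishing on $\Lambda$ and a harmonic form $\eta_\infty$, which still satisfy \eqref{eq:pairing}. Let $\mc F$ be the closed span of the values of $\eta_\infty$.

The right-hand side of \eqref{eq:gram} is $H_1$-invariant. So the representation of $\Delta$ on $\mc F$ extends to a continuous representation of $H_1$, for which $\eta_\infty$ is equivariant. The projection of $\eta_\infty$ to the $H_1$-invariant vectors is constant and harmonic, hence zero. Thus $\mc F$ has no nonzero $H_1$-invariant vectors.

Let $c$ be the projection of $c_\infty$ to $\mc F$. Since the cocycle $c$ vanishes on $\Lambda$, each vector $c(\gamma)$ is fixed by $\Lambda\cap\gamma\Lambda\gamma\inv$. This group is infinite and discrete in $H_1$, so $c(\gamma)=0$ by the Howe--Moore theorem. Then \eqref{eq:pairing} gives $\pr{d\Phi}{\eta}=0$, a contradiction.
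\end{proof}

An amenable locally compact group with property (T) is compact. Since $|\Delta:\Lambda|=|G_1:U|$, we have proved the following.

\begin{cor}\label{cor:tree}
The group $\Lambda$ has finite index in $\Delta$.
\end{cor}

\subsection{The general case}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda$ be a commensurated subgroup of $\Gamma$, and let $T$ be the set of places in $S$ at which $\Lambda$ is unbounded. Then $\Lambda\cap\Gamma_T$ has finite index in $\Lambda$ and is commensurated by $\Gamma$, so we may assume $\Lambda\le\Gamma_T$. We must show that the index is finite. This is clear if $T$ is empty. If $\prod_{v\in T}H_v$ has rank at least $2$, then $\Gamma_T$ satisfies our standing assumptions with $T$ in place of $S$, and Proposition~\ref{prop:full} applies.

In the remaining case $T=\{v\}$ and $\bG$ is of type $A_1$. There is then another place $v'\in S$. The group $\Lambda$ is an infinite subgroup of $\Gamma_{\{v\}}$ commensurated by $\Gamma_{\{v,v'\}}$, so Corollary~\ref{cor:tree} applies.
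\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
By arithmeticity, a subgroup of finite index in $\Gamma$ satisfies Hypothesis~\ref{hyp:main} with $|S|=1$. So (i) follows from Theorem~\ref{thm:main}. For (ii), apply (i) to the preimage of a compact open subgroup of the target. If this preimage has finite index, the image of $\Gamma$ is relatively compact. If it is finite, the kernel is finite and the image is discrete.
\end{proof}

Groups of rational rotations give concrete instances of Theorem~\ref{thm:main}.

\begin{ex}
Let $\SO_n$ be the special orthogonal group of $x_1^2+\dots+x_n^2$, and let $\bG$ be its simply connected cover over $\Qb$. The group $\bG(\Rb)$ is compact, and $S$-arithmetic subgroups of $\bG$ map to $S$-arithmetic subgroups of $\SO_n$ with finite kernel.

If $p\equiv1\pmod4$, then $\bG$ splits over $\Qb_p$. So for $n\ge5$, every commensurated subgroup of $\SO_n(\Zb[1/p])$ is finite or of finite index.

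If $n=3$, then $\bG$ splits at every odd prime. For distinct odd primes $p$ and $q$, it follows that $\SO_3(\Zb[1/pq])$ has exactly four commensurated subgroups up to commensurability: the trivial group, the virtually free groups $\SO_3(\Zb[1/p])$ and $\SO_3(\Zb[1/q])$, and the whole group.
\end{ex}

\end{document}
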